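\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\e{\varepsilon}\def\om{\omega}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cI{\mathcal I}\def\cG{\mathcal G}
\newcommand{\df}{\operatorname{def}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[LPP with rough rates]{Fluctuations of last passage percolation in an exponential environment with rough rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
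We prove a scaling limit for the $n^{1/3}$ fluctuations of exponential last passage percolation with weakly inhomogeneous rates that need have no continuity and no solvable structure. We assume only that the rescaled partial sums of the inhomogeneity along rows converge and are H\"older continuous of some order $H>1/2$. The limit is the directed landscape in a potential which is in general a distribution, and we construct this object. The result fails at $H=1/2$.

As an application, we show that TASEP with i.i.d.\ bond disorder of size $n^{-a}$ converges to the directed landscape when $a>1/3$. When $a<1/3$ and the disorder has a smooth density, the fluctuations are polynomially larger than $n^{1/3}$.
\end{abstract}
\maketitle

\section{Introduction}
Place independent exponential weights on the sites of $\Z^2$, and maximise the total weight of an up-right path between two given sites. If all rates equal $1$, the maximum across an $n\times n$ square is $4n$ plus a Tracy--Widom correction of order $n^{1/3}$ \cite{J}. As a function of both endpoints it converges \cite{DV} to the directed landscape $\cL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV}.

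Ciech and Georgiou \cite{CG} found the leading order of the passage time when the rates are read off a discontinuous speed function. This article concerns the next order. We ask how irregular the rates can be before the $n^{1/3}$ fluctuations are lost, and what the limit is while they persist.

Write the mean weight as $1+V$. A slowly varying $V$ affects the fluctuations once it has size $n^{-2/3}$, since a path has order $n$ sites. We show that an oscillating $V$ can be much larger, of size almost $n^{-1/3}$. What matters is the H\"older regularity of its partial sums, and the critical exponent is $1/2$. Above this exponent we prove that passage times are Lipschitz in $V$ for a norm of negative order (Theorem \ref{thm:stab}), and we identify their scaling limit (Theorem \ref{thm:lim}).

\subsection{Inhomogeneous growth models}
Laws of large numbers for macroscopically varying rates are proved in \cite{RT,GKS,Cal,CG,BGS}. Fluctuation theorems have mostly relied on exact formulas. These exist for rates of the form $a_i+b_j$ \cite{BBP,EK,BPe} and for specially designed particle systems \cite{BPt}. No such solution is known for the totally asymmetric simple exclusion process (TASEP) with general bond-dependent rates. The case of one slow bond was settled geometrically in \cite{BSS}. For random bonds, see \cite{TB,Kr} for the physical predictions and \cite{BB} for results on the flux.

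The closest work is that of Corwin and Tsai \cite{CT}. They consider \emph{weakly} asymmetric exclusion on a ring, with inhomogeneities whose partial sums are H\"older continuous of any positive order. Using the G\"artner transform, they obtain the KPZ equation with a spatial potential. They ask what survives of KPZ universality without weak asymmetry, and what the effect of rough rates is. Our hypothesis has the same form as theirs, and our theorems address these questions for total asymmetry and weak inhomogeneity. In this setting there is no linearising transform, and the admissible range of exponents is $H>1/2$ rather than $H>0$.

\subsection{Organisation of the paper}
Section \ref{sec:model} states the results. Sections \ref{sec:iid} and \ref{sec:alt} treat two examples, random bonds and alternating rates. The rest of the paper proves the general theorems.

The following heuristic guides the proof. An oscillation of $V$ with amplitude $\sigma$ and wavelength $\ell$ averages out along a geodesic. However, it changes the value of a detour of width $\ell$ and duration $\ell^{3/2}$ by $\sigma\ell^{3/2}$. This makes the detour profitable with probability of order $\sigma\ell$, so the gain per unit time is $\sigma^2\ell$. Under our hypothesis the total gain is at most $n^{1/3}(\ell/n^{2/3})^{2H-1}$. This is summable over dyadic $\ell\le n^{2/3}$ when $H>1/2$.

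Section \ref{sec:reg} estimates the probability of cheap detours. Section \ref{sec:sums} proves the averaging along geodesics, and writes nearly optimal paths as signed sums of geodesics. Section \ref{sec:proof} completes the proofs.

Several ideas are borrowed. Controlling excursions through near-maxima of a weight profile is due to Ganguly and Hammond \cite{GH}, and is developed further by Bhatia \cite{Bh2}, in both cases for dynamical models. The resampling in Lemma \ref{lem:twin} is in the spirit of \cite{CH}. Lemma \ref{lem:ref} combines two arguments of Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS1,BBS2}. Proposition \ref{prop:avg} is an analogue of averaging along irregular curves \cite{CaG}, and is related to the geodesic local times of \cite{GZ}.

\subsection{Commonly used notation}
The site $(i,j)$ is given coordinates $(x,t)=(i-j,j)$. We call $t$ its row or time. Constants $c,C>0$ may change from line to line. Integer parts of large parameters are omitted. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm, and $\R^4_\uparrow=\{(x,s;y,t):s<t\}$.

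\section{Model and results}\label{sec:model}
Let $\om(x,t)$ be i.i.d.\ exponential variables of rate $1$. For a deterministic function $V:\Z^2\to(-1,\infty)$, the inhomogeneous weights are $(1+V)\om$. Their rates are $1/(1+V)$.

We encode an up-right path as an integer-valued function $\pi$ on an integer interval $[s,t]$, with $\pi(k)\ge\pi(k-1)-1$. In each row $k\in(s,t]$ it uses the sites with $\pi(k-1)-1\le x\le\pi(k)$. It has duration $|\pi|=t-s$, displacement $\Delta\pi=\pi(t)-\pi(s)$, and $2|\pi|+\Delta\pi$ sites. Set
\[
w(\pi)=\sum_{z\in\pi}(\om(z)-2),\qquad A_V(\pi)=\sum_{z\in\pi}V(z)\om(z),\qquad
G^V(u;v)=\max_{\pi:u\to v}\{w(\pi)+A_V(\pi)\}.
\]
Thus $G^V$ is the last passage time minus $4|\pi|+2\Delta\pi$. A path attaining the maximum is a \emph{$V$-maximiser}. When $V=0$ we call it a \emph{geodesic} and write $G$ for $G^0$. Almost surely, geodesics are unique.

With $\nu_n=2^{5/3}n^{2/3}$, define
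\[
\cL^V_n(x,s;y,t)=2^{-4/3}n^{-1/3}\,G^V\big(\fl{\nu_nx},\fl{ns};\fl{\nu_ny},\fl{nt}\big).
\]
By \cite{DV}, $\cL_n^0$ converges in law to $\cL$, locally uniformly on $\R^4_\uparrow$. The variable $\cL(0,0;0,1)$ has the GUE Tracy--Widom law.

We measure the inhomogeneity by the norm
\[
\|V\|_{H,n}=\sup_{t,J}\Big(\frac{n^{2/3}}{|J|}\Big)^{H}\Big|\sum_{x\in J}V(x,t)\Big|,
\]
where $J$ runs over intervals of at most $n^{2/3}$ integers. This norm requires no regularity in $t$.

\begin{theorem}[Continuity in the rates]\label{thm:stab}
Let $H\in(1/2,1)$, let $M,\e>0$, and let $\mathcal K\subset\R^4_\uparrow$ be compact. There are $C$ and $n_0$ such that, for $n\ge n_0$ and all $V,V'$ with $\|V\|_{H,n},\|V'\|_{H,n}\le M$,
\[
\P\Big\{\sup_{\mathcal K}|\cL_n^V-\cL_n^{V'}|>C\|V-V'\|_{H,n}\Big\}\le\e .
\]
\end{theorem}

For a sequence $V_n$, the rescaled potential and its primitive are
\[
U_n(x,t)=2^{2/3}n^{2/3}V_n(\fl{\nu_nx},\fl{nt}),\qquad \Psi_n(x,t)=\int_0^xU_n(y,t)\,dy .
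\]

\begin{assumption}\label{ass}
For some $H\in(1/2,1)$ we have $\sup_n\|V_n\|_{H,n}<\infty$. The functions $\Psi_n$ converge locally uniformly to a continuous function $\Psi$.
\end{assumption}

The length $|\pi|_\cL$ of a continuous path is the infimum, over partitions $(t_i)$ of its time interval, of $\sum_i\cL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$. For bounded continuous $U$, put
\begin{equation}\label{eq:var}
\cL^U(x,s;y,t)=\sup_{\pi(s)=x,\ \pi(t)=y}\Big\{|\pi|_\cL+\int_s^tU(\pi(t'),t')\,dt'\Big\}.
\end{equation}
Under Assumption \ref{ass} the limiting potential $\partial_x\Psi$ is only a distribution, so \eqref{eq:var} does not apply to it.

\begin{theorem}[Scaling limit]\label{thm:lim}
Suppose Assumption \ref{ass} holds, and let $U^\e(x,t)=\e^{-1}(\Psi(x+\e,t)-\Psi(x,t))$.
\begin{enumerate}
\item As $\e\to0$, $\cL^{U^\e}$ converges locally uniformly in probability to a continuous random function $\cL^{\partial_x\Psi}$.
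\item The pair $(\cL_n^0,\cL_n^{V_n})$ converges in law to $(\cL,\cL^{\partial_x\Psi})$, locally uniformly on $\R^4_\uparrow$.
\end{enumerate}
In particular, if $\Psi=0$ then $\cL_n^{V_n}$ converges to the directed landscape.
\end{theorem}

\begin{remark}
Let $\Psi$ be continuous, with $\Psi(0,t)=0$ and $|\Psi(x,t)-\Psi(y,t)|\le C|x-y|^H$ for $|x-y|\le1$. Every such $\Psi$ occurs: take $V_n(x,t)=2\Psi(\frac{x+1}{\nu_n},\frac tn)-2\Psi(\frac x{\nu_n},\frac tn)$. One example is the distribution function of a self-similar Cantor measure of dimension above $1/2$, which models a fractal set of slow bonds. Another is a fractional Brownian path of Hurst index above $1/2$, held constant outside an interval.
\end{remark}

The proof also gives bounds at times much longer than $n$.

\begin{proposition}\label{prop:long}
Fix $H\in(1/2,1)$, $D\ge1$ and $\zeta\in(0,1)$. Uniformly over $\|V\|_{H,n}\le1$ and $n\le S\le n^D$, with probability tending to $1$ we have $|G^V(0,0;0,S)|\le Sn^{-2/3+\zeta}$, and the $V$-maximiser uses only sites with $|x|\le Sn^{-1/3+\zeta}$.
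\end{proposition}

\subsection{The random-bond model}
If $V$ depends only on $x$, the model is TASEP with jump rate $1/(1+V(x))$ across bond $x$. Starting from the step initial condition, the $n$th particle crosses bond $0$ at time $4n+G^V(0,0;0,n)$.

\begin{theorem}\label{thm:iid}
Let $(\xi_x)$ be i.i.d., bounded, centred and independent of $\om$. Let $V_n(x,t)=n^{-a}\xi_x$ and $G_n=G^{V_n}(0,0;0,n)$, and fix $\e>0$.
\begin{enumerate}
\item If $a>1/3$, then for almost every $\xi$ we have $\cL_n^{V_n}-\cL_n^0\to0$ locally uniformly in probability. Hence $\cL^{V_n}_n$ converges in law to $\cL$, and $2^{-4/3}n^{-1/3}G_n$ has a GUE Tracy--Widom limit.
\item If $0<a\le1/3$, then for almost every $\xi$ we have $|G_n|\le n^{1-2a+\e}$ with probability tending to $1$.
\item Suppose $0<a<1/3$ and $\xi_0$ has a density whose square root is Lipschitz on $\R$. Then, under the joint law of $\xi$ and $\om$,
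\[
\sup_{b\in\R}\P\{|G_n-b|\le n^{(1-a)/2-\e}\}\to0 .
\]
So no deterministic centring makes $n^{-1/3}G_n$ tight.
\end{enumerate}
\end{theorem}

In other words, disorder of strength $\sigma$ destroys the Tracy--Widom behaviour at time $\sigma^{-3+o(1)}$. Bounding $A_V$ by the supremum of $|V|$ would only reach time $\sigma^{-3/2}$.

\subsection{The alternating model}
This example shows that the exponent $1/2$ cannot be improved.

\begin{proposition}\label{prop:alt}
Let $V_n(x,t)=\theta n^{-1/3}(-1)^{x+t}$ with $\theta>0$. Then $\|V_n\|_{H,n}=\theta n^{(2H-1)/3}$ and $\Psi_n\to0$. Along even $n$, however, $2^{-4/3}n^{-1/3}G^{V_n}(0,0;-1,n)$ converges in law to $\cL(0,0;0,1)+2^{2/3}\theta^2$. Consequently Theorem \ref{thm:lim} is false for $H\le1/2$, and Theorem \ref{thm:stab} is false for $H<1/2$.
\end{proposition}

\begin{remark}
All our rates tend to $1$, so the results do not describe fluctuations at a jump of order one in the speed function. We also do not identify a limit at $a=1/3$. There the heuristic above suggests that a centring of order $n^{1/3}\log n$ is needed.
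\end{remark}

\section{The random-bond model}\label{sec:iid}
\begin{proof}[Proof of Theorem \ref{thm:iid}]
We may set $V_n=0$ for $|x|>n^2$, since no relevant path reaches such sites. By Hoeffding's inequality and Borel--Cantelli, almost surely for large $n$ we have $|\sum_J\xi_x|\le|J|^{1/2}\log n$ for all intervals $J\subset[-n^2,n^2]$. Hence
\[
\|V_n\|_{H,m}\le n^{-a}m^{2H/3}\log n\qquad\text{for all }m\text{ and all }H>1/2 .
\]
For (1), take $m=n$ and $H$ close to $1/2$, and apply Theorem \ref{thm:stab} with $V'=0$.

Now let $a\le1/3$. Take $\zeta<\min(a,\e/2)$ and $m=n^{3a-\zeta}$. For $H$ close to $1/2$ the norm above is at most $1$. Apply Proposition \ref{prop:long} with $m$ in place of $n$, and with $S=n$. With probability tending to $1$, $|G_n|\le n^{1-2a+2\zeta}$ and the maximiser stays in $|x|\le B:=n^{1-a+2\zeta}$. This proves (2).

For (3) we use a perturbation of the kind in \cite{Ch}. For $\theta\in[0,1]$, add $\theta B^{-1/2}$ to each $\xi_x$ with $|x|\le B$. Let $G(\theta)$ be the resulting maximum over paths in this strip. Then $G(0)=G_n$ with probability tending to $1$. Each shifted coordinate contributes at most $C\theta^2/B$ to the squared Hellinger distance. So the laws of $G(\theta)$ and $G(0)$ are within $C\theta$ in total variation.

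With probability tending to $1$, all the maximisers for $\theta\in[0,1]$ have $\sum_{z\in\pi}\om(z)\ge n$, by comparison with the path $\pi\equiv0$. On this event $G(\theta)$ increases at rate at least $n^{1-a}B^{-1/2}=n^{(1-a)/2-\zeta}$. The set of $\theta$ with $|G(\theta)-b|\le n^{(1-a)/2-\e}$ then has measure $o(1)$, uniformly in $b$. Averaging over $\theta\in[0,\theta_0]$ bounds the probability in (3) by $C\theta_0+o(1)$. Finally let $\theta_0\to0$.
\end{proof}

\section{The alternating model}\label{sec:alt}
\begin{proof}[Proof of Proposition \ref{prop:alt}]
Put $\sigma=\theta n^{-1/3}$. Sums of $V_n$ over row intervals equal $0$ or $\pm\sigma$, which gives the first two claims.

The passage time is taken across an $n\times n$ square whose columns have means $1\pm\sigma$ alternately. By \cite[Proposition 6.1]{BBP}, it has the law of the largest eigenvalue of a complex Wishart matrix with these population eigenvalues. By \cite[Theorem 1]{EK}, after subtracting $n\mu_n$ and dividing by $(2^{4/3}+o(1))n^{1/3}$ it converges to the GUE Tracy--Widom law, where
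\[
\mu_n=\min_{0<z<1/(1+\sigma)}\Big\{\frac1z+\frac12\sum_\pm\frac{1\pm\sigma}{1-z(1\pm\sigma)}\Big\}.
\]
That theorem requires the population eigenvalues to stay in a compact subset of $(0,\infty)$, and $(1+\sigma)$ times the minimiser to stay away from $1$. Both hold, because the minimiser is $1/2+O(\sigma^2)$. At $z=1/2$ the expression equals $4/(1-\sigma^2)$. Therefore $n\mu_n=4n+4\theta^2n^{1/3}+o(1)$.
\end{proof}

\section{Regularity properties of near-maximal paths}\label{sec:reg}
This section concerns only the homogeneous weights $\om$.

\subsection{Scales}
Fix $H\in(1/2,1)$. Put $d=(2H-1)/12$, $\kappa=10^{-6}d$, $T_0=n^{d/8}$ and $T_1=n^{d/4}$. For a duration $T$, set
\[
K_T=(n/T)^\kappa,\qquad e_k(T)=n^{1/3}(T/n)^{2/3+(4-k)d}\quad(k=0,1,2,3).
\]
Set $r(T)=K_TT^{2/3}$ for $T\ge T_0$, and $r(T)=r(T_0)$ for $T<T_0$.

Throughout, $n$ is large and scales satisfy $T\le\delta_0n$ with $\delta_0$ small. Thus $K_T$ exceeds any given constant. We use the following facts without comment:
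\begin{gather*}
K_T^{10^4}=(n/T)^{d/100},\qquad K_{T'}\le K_T^{1.01}\ \text{ if }T'\ge TK_T^{-10^4},\\
e_0(T)=n^{-2H/3}T^{(1+2H)/3},\qquad e_k(T)=(T/n)^de_{k+1}(T),\qquad e_3(T)\le(T/n)^{1/3}T^{1/3}.
\end{gather*}
Note also that $\sup|V|\le\|V\|_{H,n}\,e_0(1)$.

A statement at scale $T$ holds \emph{with overwhelming probability} (w.o.p.) if, for every $p$, it fails with probability at most $C_p(T/n)^p$. A \emph{$\tau$-cell} is a rectangle of width $\tau^{2/3}$ and height $\tau$. For a fixed but arbitrary $D\ge1$, let
\[
\cR_T=\{(x,t):|x|\le(n/T)^Dn^{2/3},\ |t|\le(n/T)^Dn\}.
\]
For $\tau\le T$, this set is covered by at most $C(n/\tau)^{2D+2}$ $\tau$-cells. So if a statement holds w.o.p.\ in each cell at its own scale, then it holds w.o.p.\ at scale $T$ simultaneously for all dyadic $\tau\le T$ and all these cells. By increasing $D$, we always take such statements to hold on $10\cR_T$ as well.

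\begin{definition}
The \emph{deficit} of a path $\pi$ from $u$ to $v$ is $\df(\pi)=G(u;v)-w(\pi)$. The path is
\begin{enumerate}
\item \emph{regular} if $|\pi|\ge T_0$ and $|\Delta\pi|\le r(|\pi|)/2$;
\item \emph{tame} if $|\Delta\pi'|\le r(|\pi'|)$ for all subpaths $\pi'$;
\item a \emph{quasi-geodesic} if it is tame and $\df(\pi')\le e_3(|\pi'|)$ for all subpaths $\pi'$.
\end{enumerate}
Two paths \emph{meet} at time $t$ if they take the same value at $t$.
\end{definition}

Whether $\pi$ is a quasi-geodesic depends only on the weights in the rows that it uses. The deficit of a subpath is at most that of the whole path.

\subsection{Straightness}
Let $q(x,\tau)=(\sqrt{\tau+x}-\sqrt\tau)^2$. This function is convex and homogeneous, hence subadditive, and it is comparable to $x^2/(\tau+|x|)$.

We use the following estimate \cite[Theorems 4.1 and 4.2]{BGZ}. Take a parallelogram of height $\tau$, width $\tau^{2/3}$ and slope $|dx/dt|\le3/4$. Let $u,v$ range over its points at time separation at least $\tau/4$. Then
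\begin{equation}\label{eq:bgz}
\P\big\{\sup|G(u;v)+q(v-u)|>\lambda\tau^{1/3}\big\}\le Ce^{-c\lambda}.
\end{equation}

\begin{lemma}\label{lem:fl}
W.o.p., $\om\le\log^2n$ on $\cR_T$, and the following bounds hold whenever $v-u=(x,\tau)$, $1\le\tau\le T$, and $u$ or $v$ lies in $\cR_T$:
\begin{align}
|G(u;v)+q(x,\tau)|&\le K_\tau\tau^{1/3}&&\text{if }|x|\le\min(\tau/2,n^{2/3}),\label{eq:fa}\\
G(u;v)&\le K_\tau\tau^{1/3}-cq(x,\tau)&&\text{for all }x\ge-\tau.\label{eq:fb}
\end{align}
\end{lemma}
\begin{proof}
The first claim is a union bound, and so is \eqref{eq:fa}, using \eqref{eq:bgz}. For \eqref{eq:fb} with $|x|\le\tau/2$, use \eqref{eq:bgz} with $\lambda=c(K_\tau+q\tau^{-1/3})$. The resulting bounds are summable over the slopes of the parallelograms.

If $|x|>\tau/2$, then $q\ge c(\tau+|x|)$. The uncentred passage time has the law of the squared norm of a complex Gaussian matrix \cite{J}. By Gaussian concentration, \eqref{eq:fb} fails for a given pair with probability at most $C\exp(-c(K_\tau+\tau+|x|))$. We can sum this over all pairs, because $K_\tau+\tau\ge n^{\kappa/2}$.
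\end{proof}

\begin{lemma}\label{lem:st}
On the event of Lemma \ref{lem:fl}, the following hold for paths with endpoints in $\cR_T$ and duration $\tau\in[T_0,T]$.
\begin{enumerate}
\item If $|\Delta\pi|\le100r(\tau)$ and $\df(\pi)\le\tau^{1/3}$, then $\pi$ stays within $CK_\tau^{1/2}\tau^{2/3}$ of its chord.
\item If moreover $\pi$ is regular, then $|\Delta\pi'|\le r(|\pi'|)$ for all subpaths with $\max(|\pi'|,T_0)\ge\tau/6$. If also $\tau\ge3T_0$, its subpaths of duration $\tau/3$ are regular.
\item Regular geodesics are tame.
\item Let $v-u=(x,\tau)$ with $|x|\le50r(\tau)$, and let $T_0^{2/3}\le\ell\le\tau^{2/3}$. Moving $u$ or $v$ horizontally by at most $\ell$ changes $G(u;v)$ by at most $CK_{\ell^{3/2}}^2\sqrt\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point of $\pi$ splits $(\Delta\pi,\tau)$ into two vectors $(x_i,\tau_i)$, with $q$-values $q_1,q_2$. By Lemma \ref{lem:fl}, $q_1+q_2\le CK_\tau^2\tau^{1/3}$, so $|x_i|\le Cr(\tau)$. If $|x_i|>\tau_i/2$ for some $i$, then $|x_i|+\tau_i\le Cq_i\le\tau^{2/3}$, and the point is close to the chord. Otherwise \eqref{eq:fa} gives
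\[
q_1+q_2-q(\Delta\pi,\tau)\le CK_\tau\tau^{1/3}.
\]
By uniform convexity, the left side is at least $c/\tau$ times the squared distance to the chord. This proves (1).

For (2), put $\tau'=\max(|\pi'|,T_0)\ge\tau/6$. Part (1) gives $|\Delta\pi'|\le\big(\frac12(\tau'/\tau)^{1/3}+CK_\tau^{-1/2}\big)r(\tau')$, which implies both claims. Part (3) follows from (2) by induction on the duration.

In (4), by (1), subpaths of the geodesic of duration $c\tau$ are regular, provided $c$ is small and $c\tau\ge T_0$. Hence, by (1) and (3), the geodesic moves at most $Cr(s)$ in any time $s$. Reroute its first or last $s=\ell^{3/2}$ rows to the new endpoint. By \eqref{eq:fa} this costs at most $CK_s^2s^{1/3}$. The reverse inequality is proved in the same way.
\end{proof}

\subsection{Reference geodesics}\label{sub:ref}
Fix $T\ge T_0$ and write
\[
K=K_T,\qquad r=r(T),\qquad\rho=K^{-40}T^{2/3},\qquad\cI=[-12r,12r].
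\]
A \emph{reference pair} consists of $u=(x,-32T)$ and $v=(y,32T)$ with $x,y\in\rho\Z\cap[-11r,11r]$. There are at most $K^{83}$ such pairs. For a given pair, let $\gamma$ be its geodesic, and define the \emph{gap}
\[
g(z)=G(u;v)-G(u;z)-G(z;v)\ge0 .
\]
Let $\cG$ be the event of Lemma \ref{lem:fl} at scale $100T$. On $\cG$, by Lemma \ref{lem:st}, $\gamma$ stays in $\cI$ and its subpaths of duration at most $T$ are tame.

A \emph{crossing path} is a quasi-geodesic $\pi$ on $[-33T,33T]$ with $|\pi(0)|\le2T^{2/3}$. It stays in $[-10.5r,10.5r]$. The next lemma reduces the study of all crossing paths to the reference pairs.

\begin{lemma}\label{lem:ref}
With probability at least $1-CK^{-10}$, the following holds. If $\pi$ is a crossing path and both points of a reference pair are within horizontal distance $\rho$ of $\pi$, then $g(\pi(t),t)\le e_3(64T)$ for $|t|\le31T$.
\end{lemma}
\begin{proof}
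\emph{Step 1.} For $u\in\cI\times\{-T\}$ and $v\in\cI\times\{T\}$, put
\[
I_y=G(u;y,0)-G(u;y-1,0)+2,\qquad J_y=G(y-1,0;v)-G(y,0;v)+2 .
\]
The profile $f(y)=G(u;y,0)+G(y,0;v)$ has increments $I_y-J_y$. Call $k\in\rho\Z\cap\cI$ \emph{visited} if, for some such $u,v$, there is $y$ with $|y-k|\le\rho$ and $f(y)\ge\max f-\sqrt\rho$. We claim that, with probability at least $1-CK^{-10}$, for every visited $k$ the numbers $I_y,J_y$ with $k-\rho<y\le k+\rho$ do not depend on $u,v$.

Let $\mu=K^2T^{-1/3}$. Let $I^\pm_y$ be the horizontal increments on row $0$ of the backward Busemann functions whose increments have rates $\frac12\mp\mu$. Define $J_y^\pm$ in the same way from the rows above $0$, so that they are independent of $I^\pm$.

The corresponding semi-infinite geodesics have slopes of order $\pm\mu$. The probability that such a geodesic deviates from its direction by $\lambda T^{2/3}$ after time $T$ is at most $Ce^{-c\lambda^3}$ \cite{Bh1,EJS}. So w.o.p.\ those started from $[-13r,13r]$ pass on the two opposite sides of $\cI$ at times $\pm T$. The path-crossing inequality then gives
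\[
I_y^-\le I_y\le I_y^+,\qquad J_y^-\le J_y\le J_y^+\qquad\text{for all }u,v\text{ and }|y|<13r.
\]

By \cite[Section 3]{FS}, $I^-$ and $I^+$ are jointly distributed as the service and inter-departure times of a stationary M/M/1 queue. With inter-arrival times $\alpha_y$ and sojourn times $R_y$,
\[
I^+_y=I^-_y+(\alpha_y-R_{y-1})^+,\qquad R_y=I_y^-+(R_{y-1}-\alpha_y)^+ .
\]
By Burke's theorem, $R_l$ is exponential of rate $2\mu$, and $(I_y^+)_{y\le l}$, $R_l$ and $(I^-_y)_{y>l}$ are independent. The reflected statement holds for $J^\pm$: there are sojourn times $R'_l$ such that $(J^+_y)_{y>l}$, $R_l'$ and $(J_y^-)_{y\le l}$ are independent.

Since $\mu\rho\le\sqrt\rho$, random walk bounds show that two further things hold w.o.p.\ for all $k$. First, every $f$ varies by at most $K\sqrt\rho/2$ on $[k-\rho,k+\rho]$. Second, if $R_{k-\rho}$ and $R'_{k+\rho}$ exceed $K\sqrt\rho$, then neither queue is idle on this interval, so $I^+=I^-$ and $J^+=J^-$ there. A visited $k$ that violates the claim therefore satisfies all three of
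\begin{gather*}
\min_{m\le T^{2/3}}\sum_{y=k-\rho-m+1}^{k-\rho}(I^+_y-J_y^-)\ge-K\sqrt\rho,\qquad
\min_{m\le T^{2/3}}\sum_{y=k+\rho+1}^{k+\rho+m}(J^+_y-I_y^-)\ge-K\sqrt\rho,\\
\min(R_{k-\rho},R'_{k+\rho})\le K\sqrt\rho .
\end{gather*}
These three events are independent. The third has probability at most $4\mu K\sqrt\rho$.

Each of the two walks ever goes below $-\lambda$ with probability $\frac{1-2\mu}{1+2\mu}e^{-2\mu\lambda}$. By the exponential martingale, it is negative at some step after $T^{2/3}$ with probability at most $(1-4\mu^2)^{T^{2/3}}\le e^{-4K^4}$. So the first two events also have probability at most $C\mu K\sqrt\rho$. Summing over $k$ gives
\[
C(r/\rho)(\mu K\sqrt\rho)^3=CK^{41}K^{-51}=CK^{-10},
\]
which proves the claim.

\emph{Step 2.} Apply the claim at times $\pm32T$, and assume $\cG$. Let $(u,v)$ be the reference pair, and let $u_1,v_1$ be the points of $\pi$ at the same times. Both $u$ and $v$ are visited, since $e_3(2T)\le\sqrt\rho$. Hence $G(u;z)-G(u_1;z)$ equals a constant $c_1$ on $\cI\times\{-31T\}$, and $G(z;v)-G(z;v_1)$ equals a constant $c_2$ on $\cI\times\{31T\}$.

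As $\gamma$ stays in $\cI$, we get $G(u;v)\le G(u_1;v_1)+c_1+c_2$. For $z$ on $\pi$ between times $\pm31T$, we get $G(u;z)+G(z;v)\ge w(\pi|_{[-32T,32T]})+c_1+c_2$. Subtracting proves the lemma.
\end{proof}

\subsection{Cheap detours}
\begin{lemma}\label{lem:twin}
Fix a reference pair and $\eta>0$.
\begin{enumerate}
\item For $|t|\le31T$ and $3T_0^{2/3}\le b\le T^{2/3}$,
\[
\P\big(\cG\cap\{g(x,t)\le\eta\text{ for some }x\text{ with }|x-\gamma(t)|\ge b\}\big)\le CK_{b^{3/2}}^2\,\eta\,b^{-1/2}.
\]
\item Let $N(\eta)$ count the sites of $\gamma$ that are avoided by some path from $u$ to $v$ of deficit at most $\eta$. Then $\E N(\eta)\le CT\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h(x)$ be the uncentred passage time from $u$ to $(x,t)$, for $x$ up to the column of $v$. The RSK correspondence realises $h$ as the top line of a Gelfand--Tsetlin pattern, which is uniformly distributed given its last level (see \cite{J,Ba}). Condition on the rest of the pattern, on the last value of $h$, and on the rows above $t$. Then $h$ is uniform among nondecreasing sequences with the given last value that lie above a given floor.

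Let $\ell=\fl{b/2}$, and let $k\in\ell\Z$ be such that $[k,k+\ell]$ meets $\cI$. Set
\[
Y=h(k)-h(k-\ell),\qquad Y'=h(k+2\ell)-h(k+\ell).
\]
Condition further on $Y+Y'$, on the ratios of the increments within each of these two blocks, and on all other increments. Increasing $Y$ raises $h$ on $(k-\ell,k+2\ell)$ and leaves it unchanged elsewhere. So the conditional density of $Y$ is proportional to $(YY')^{\ell-1}$, truncated only from below.

Let $Z_k$ be the maximum of $G(u;x,t)+G(x,t;v)$ over $[k,k+\ell]$, minus its maximum outside $(k-\ell,k+2\ell)$. Under the conditioning, $Z_k$ equals $Y$ plus a constant.

On $\cG$, Lemma \ref{lem:st}(4) puts $Y$ and $Y'$ within $L\sqrt\ell$ of $2\ell$, where $L=CK_{b^{3/2}}^2\le\sqrt\ell/4$. Starting at any such value of $Y$, the log-density has derivative $O(L/\sqrt\ell)$ on an interval of length $\sqrt\ell/L$ to the right. The density at that value is therefore at most $CL/\sqrt\ell$ times the mass to its right. It follows that
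\[
\P(\cG\cap\{0\le Z_k\le\eta\})\le CL\eta\,\ell^{-1/2}\,\P\{Z_k>0\}.
\]
The event in (1) forces $0\le Z_k\le\eta$ for some $k$. At most three of the $Z_k$ are positive, so summing over $k$ proves (1).

For (2), condition on all weights except $\om(z)$. Then $z\in\gamma$ exactly when $\om(z)$ exceeds a threshold, and $z$ is counted only if the excess is at most $\eta$. By memorylessness this has probability at most $\eta\P\{z\in\gamma\}$. Now sum over $z$.
\end{proof}

Next we show that quasi-geodesics cannot run side by side without meeting. Put $b(T)=K_T^{-50}T^{2/3}$. For $T\ge T_1$, a tame path moves at most $b(T)/8$ in time $TK_T^{-100}$.

\begin{lemma}\label{lem:meet}
Let $T\ge T_1$. W.o.p., any two quasi-geodesics $\pi,\pi'$ on $[0,T]$ with $|\pi(0)|\le T^{2/3}$ and $\max|\pi-\pi'|\le b(T)$ meet.
\end{lemma}
\begin{proof}
Let $T'=T/K$. Consider pairs of crossing paths at scale $T'$ that stay within $b(T)$ of each other. If $T'\le n^{1/10}$, let $E$ be the event that every such pair meets at time $0$. Otherwise, let $E$ be the event that every such pair stays within $b(T')$ on $[0,T']$. We claim that $\P(E^c)\le K^{-5}$.

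The distance $b(T)$ is less than half the mesh $\rho$ at scale $T'$. So, on the event of Lemma \ref{lem:ref}, both paths have gap at most $\eta=e_3(64T')$ on $[0,T']$ for a common reference pair.

In the first case $T'\eta\le Cn^{-1/6}$. By Lemma \ref{lem:twin}(2), $N(\eta)=0$ for all reference pairs, except with probability $CK^{84}n^{-1/6}$. Both paths then pass through $\gamma(0)$.

In the second case, apply Lemma \ref{lem:twin}(1) with $b=b(T')/4$ to all reference pairs, at times spaced $T'K_{T'}^{-100}$ apart. Outside $\cG^c$ and an event of probability $K^{300}(T/n)^{1/3}$, both paths are within $b(T')/4$ of $\gamma$ at these times. Tameness handles the times in between. This proves the claim.

The interval $[0,T]$ contains at least $K/67$ disjoint time intervals of length $66T'$. For each one, at most $CK^2$ translates of $E$ cover all possible positions of $\pi$. These translates all occur with probability at least $1/2$, independently for different intervals. So w.o.p.\ every pair in the lemma either meets, or stays within $b(T')$ on one of a fixed list of intervals of length $T'$.

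In the second alternative, repeat the argument at scale $T'$, in all the cells that can occur. The process stops when the scale falls below $n^{1/10}$. The failure probabilities are summable over scales and cells.
\end{proof}

For a reference pair and a time interval $J$, let $E(J,\eta)$ be the event that some quasi-geodesic on $J$ has gap at most $\eta$ at all times in $J$, but does not meet $\gamma$ in $J$.

\begin{proposition}\label{prop:sep}
There is an event $\cG'\subset\cG$, holding w.o.p., such that for every reference pair, every $\eta>0$ and every $J\subset[-31T,31T]$ of length $\tau\in[4T_1,T]$,
\[
\P(\cG'\cap E(J,\eta))\le K_\tau^{150}\,\eta\,\tau^{-1/3}.
\]
\end{proposition}
\begin{proof}
Intersect $\cG$ with the events of Lemma \ref{lem:meet} for all dyadic subintervals of $[-31T,31T]$ with length in $[T_1,T]$, and all cells covering $\cI$. This defines $\cG'$.

Choose a dyadic $J'\subset J$ of length $\tau'\ge\tau/4$. On $\cG'\cap E(J,\eta)$, the path is more than $b(\tau')$ away from $\gamma$ at some time in $J'$. By tameness, it is more than $b(\tau')/2$ away at one of $K_{\tau'}^{100}$ equally spaced times. Apply Lemma \ref{lem:twin}(1) at each of these times.
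\end{proof}

Lemma \ref{lem:ref}, Proposition \ref{prop:sep} and a union bound over reference pairs give the following.

\begin{corollary}\label{cor:meet}
Let $T\ge n^{d/3}$. With probability at least $1-K^{-6}$, for every crossing path there is a reference geodesic that it meets in each of the four intervals of length $T/K^4$ having $0$ or $T$ as an endpoint.
\end{corollary}

\section{Sums along near-maximal paths}\label{sec:sums}
We first give a lemma that turns moderate probability estimates into moment bounds. Let $\mathcal P$ be the class of tame geodesics or the class of quasi-geodesics. Let $F\ge0$ be a functional on $\mathcal P$ that is subadditive under concatenation, with $F(\pi)$ depending only on the weights in the rows of $\pi$. For $p\ge100$, set
\[
X(T)=\sup_{T\text{-cells }\mathsf C}\big\|\max\{F(\pi):\pi\in\mathcal P,\ |\pi|\le T,\ \pi\text{ starts in }\mathsf C\}\big\|_p .
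\]

\begin{lemma}\label{lem:boot}
Suppose that, in every translate of the setting of Section \ref{sub:ref},
\begin{equation}\label{eq:hyp}
\P\{F(\pi|_{[0,T]})>\lambda\text{ for some crossing path }\pi\in\mathcal P\}\le K^{-5}.
\end{equation}
Then $X(KT)\le K\lambda+C_pK^{3/p}X(T)$.
\end{lemma}
\begin{proof}
Cut time into slabs of height $T$. The paths counted by $X(KT)$ from a given cell use at most $CK$ slabs. By tameness they use at most $CK^2$ $T$-cells in each slab.

Let $Y_i$ be the largest value of $F$ on a path of $\mathcal P$ that lies in slab $i$ and starts in one of these cells. Let $B_i$ indicate that the event in \eqref{eq:hyp} occurs for one of these cells. Then $\|Y_i\|_p\le CK^{2/p}X(T)$ and $\E B_i\le CK^{-3}$. By subadditivity,
\[
F(\pi)\le K\lambda+70\max_iY_i+\sum_iY_iB_i ,
\]
where the middle term accounts for the slabs near the ends of $\pi$.

The variables $Y_iB_i$ are independent along each residue class modulo $67$. Rosenthal's inequality for nonnegative variables gives
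\[
\Big\|\sum_iY_iB_i\Big\|_p\le C_p\sum_i\|Y_i\|_2(\E B_i)^{1/2}+C_p\Big(\sum_i\E Y_i^p\Big)^{1/p}\le C_pK^{3/p}X(T).
\]
The norm $\|\max_iY_i\|_p$ obeys the same bound.
\end{proof}

We use the lemma to prove $X\le e_k$ by induction, for $k=1,2$ and scales up to $\delta_pn$. Scales up to $n^{d/2}$ are checked directly. Given a larger scale $T_*$, choose $T\ge n^{d/3}$ with $K^{3/4}T\le T_*\le KT$. It suffices to verify \eqref{eq:hyp} with $\lambda=e_k(T)/K$, assuming the bound below $T_*$. Indeed, we then get
\[
X(T_*)\le(1+C_pK^{3/p})e_k(T)\le K^{1/2}e_k(T)\le e_k(T_*).
\]
Once this is known for all large $p$, Markov's inequality gives $F(\pi)\le K_{|\pi|}e_k(|\pi|)$ w.o.p.

\begin{proposition}[Averaging along geodesics]\label{prop:avg}
Let $\|V\|_{H,n}\le1$. W.o.p., uniformly in $V$, every tame geodesic $\pi$ of duration $\tau\le T$ that starts in $\cR_T$ satisfies $|A_V(\pi)|\le K_\tau e_1(\tau)$.
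\end{proposition}
\begin{proof}
Take $F=|A_V|$ on tame geodesics, and $k=1$. For $T\le n^{d/2}$, the paths have at most $3n^{d/2}$ sites, so $X(T)\le C_pn^{d/2}e_0(1)\log n\le e_1(1)$.

We turn to the inductive step. On the event of Corollary \ref{cor:meet}, every crossing geodesic coincides on $[0,T]$ with a reference geodesic. So it suffices to show, for one reference pair $(u,v)$, that
\begin{equation}\label{eq:goal}
\P\{|A_V(\gamma|_{[0,T]})|>e_1(T)/K\}\le K^{-90}.
\end{equation}
Split $[0,T]$ into $m=K^{400}$ equal blocks, and let $\gamma_i$ be the part of $\gamma$ in block $i$. Put $S_i=A_V(\gamma_i)$ if $\gamma_i$ is tame and starts in $\cI$, and $S_i=0$ otherwise. On $\cG$ we have $A_V(\gamma|_{[0,T]})=\sum_iS_i$. At a given time, fewer than $m$ cells of scale $T/m$ cover $\cI$. The inductive hypothesis therefore gives
\[
\|S_i\|_4\le s:=m^{1/100}e_1(T/m).
\]
We will prove that
\begin{equation}\label{eq:cov}
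|\E S_iS_j|\le s^2/m\qquad\text{for }j\ge i+2 .
\end{equation}
This gives $\E(\sum_iS_i)^2\le4ms^2\le m^{-1/4}e_1(T)^2$, and \eqref{eq:goal} follows from Chebyshev's inequality.

To prove \eqref{eq:cov}, we slide the upper part of the environment sideways. Let $t_*$ be the midpoint of block $i+1$, let $\ell=m^{-8}T^{2/3}$, and let $0\le y<\ell$. Define $\om^y(x,t)=\om(x-y,t)$ for $t>t_*$, and $\om^y=\om$ on the other rows. Then $\om^y$ has the same law as $\om$.

Let $\gamma^y$ be the geodesic from $u$ to $v$ for $\om^y$, and let $z_*$ be its point at time $t_*$. Write $z-y$ for the horizontal translate of a point $z$. The paths
\[
\gamma^-=\gamma^y|_{[-32T,t_*]},\qquad\gamma^+=\gamma^y|_{[t_*,32T]}-y
\]
are geodesics for $\om$, from $u$ to $z_*$ and from $z_*-y$ to $v-y$.

Suppose $\cG'$ holds for both $\om$ and $\om^y$. By Lemma \ref{lem:st}(4), each shift of an endpoint by $y$ in what follows changes $G$ by at most $\eta=K^3\sqrt\ell$. The point $z_*$ maximises $G(u;z)+G(z-y;v-y)$ on row $t_*$. Comparing it with the point of $\gamma$ on that row gives
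\[
G(u;z_*)+G(z_*-y;v-y)\ge G(u;v)-2\eta .
\]
For $z$ on $\gamma^-$, and for $z$ on $\gamma^+$ up to time $2T$, we have respectively
\begin{align*}
G(u;z)+G(z;v)&\ge G(u;z_*)+G(z_*;v),\\
G(u;z)+G(z;v)&\ge G(u;z_*-y)+G(z_*-y;v-y)-\eta .
\end{align*}
In both cases it follows that $g(z)\le4\eta$.

Apply Proposition \ref{prop:sep} to the two halves of block $i+1$ and to $[T,2T]$. Except with probability $CK^{160}m^{1/3-4}\le m^{-3}$, the path $\gamma^-$ meets $\gamma$ in the first of these intervals, and $\gamma^+$ meets $\gamma$ in the other two. By uniqueness of geodesics, $\gamma^-=\gamma$ on block $i$ and $\gamma^+=\gamma$ on block $j$. Hence
\[
S_i(\om^y)=S_i(\om),\qquad S_j(\om^y)=S_j^y(\om),
\]
where $S_j^y$ is defined like $S_j$, with $V(x+y,t)$ in place of $V(x,t)$. The definition of $X$ is invariant under translations of $V$, so $\|S_j^y\|_4\le s$. H\"older's inequality now gives
\[
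|\E S_iS_j-\E S_iS_j^y|\le2s^2m^{-3/2}.
\]

Finally, average over $y$. The average of $V(x+y,t)$ is at most $\ell^{H-1}n^{-2H/3}$ in absolute value, and $\|\sum_{z\in\gamma}\om(z)\|_2\le CT$. Therefore
\[
\Big\|\frac1\ell\sum_{y}S^y_j\Big\|_2\le CT\ell^{H-1}n^{-2H/3}\le Cm^4e_0(T)\le\frac s{2m}.
\]
This proves \eqref{eq:cov}.
\end{proof}

To pass from geodesics to quasi-geodesics, identify a path with the indicator function of its sites. Define
\[
\Phi(\pi)=\inf\Big\{\sum_kK_{|\gamma_k|}e_1(|\gamma_k|):\ \pi=\sum_k\pm\gamma_k\Big\}.
\]
Here the $\gamma_k$ are tame geodesics, defined on subintervals of the time interval of $\pi$, that stay within $n^{2/3}$ of $\pi$. The functional $\Phi$ is subadditive and depends only on the rows of $\pi$.

\begin{proposition}[Decomposition of quasi-geodesics]\label{prop:dec}
W.o.p., every quasi-geodesic $\pi$ of duration $\tau\le T$ that starts in $\cR_T$ satisfies $\Phi(\pi)\le K_\tau e_2(\tau)$.
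\end{proposition}
\begin{proof}
Take $F=\Phi$, $k=2$ and $p\ge3/\kappa$. Every path of duration $1$ is a geodesic. Hence $\Phi(\pi)\le|\pi|n^\kappa e_1(1)\le e_2(1)$ for tame paths with $|\pi|\le n^{d/2}$.

For the inductive step, use Markov's inequality and a union bound over scales and cells. With probability at least $1-K^{-6}$, the bound in the proposition holds for all quasi-geodesics in $\cI\times[0,T]$. Assume this, together with $\cG'$ and the event of Corollary \ref{cor:meet}.

Let $\pi$ be a crossing path. It meets a reference geodesic $\gamma$ at times $t_1\in[0,T/K^4]$ and $t_2\in[T-T/K^4,T]$. Then
\[
\pi|_{[0,T]}=\pi|_{[0,t_1]}+\pi|_{[t_2,T]}+\gamma|_{[t_1,t_2]}+\sum_I(\pi|_I-\gamma|_I).
\]
The sum runs over excursions, that is, intervals $I\subset[t_1,t_2]$ of length at least $2$ between consecutive meeting times. The first three terms contribute at most $e_2(T)/(2K)$ to $\Phi$.

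An excursion contributes at most $2K_{|I|}e_2(|I|)$, and at most $2e_2(1)$ if $|I|\le32T_1$. Splicing $\pi|_I$ into $\gamma$ gives a path of deficit at most $e_3(|I|)$. This has two consequences.

First, there are at most $N(e_3(32T_1))$ excursions with $|I|\le32T_1$, since each avoids a different site of $\gamma$. Second, a longer excursion has $4\tau<|I|\le8\tau$ for some dyadic $\tau\in[4T_1,T]$. Its interior contains a dyadic interval $J$ of length $\tau$, and $E(J,e_3(8\tau))$ occurs.

So the excursions contribute at most
\[
\Sigma=2e_2(1)N(e_3(32T_1))+C\sum_\tau K_\tau e_2(\tau)\,\#\{J\subset[0,T]\text{ dyadic}:|J|=\tau,\ E(J,e_3(8\tau))\}.
\]
This quantity depends on the reference pair but not on $\pi$. We have $e_2(\tau)e_3(\tau)\tau^{-4/3}=n^{-2/3}(\tau/n)^{3d}$. Hence Lemma \ref{lem:twin}(2) and Proposition \ref{prop:sep} give
\[
\E[\Sigma\,\mathbf 1_{\cG'}]\le CTn^{-2/3}\Big(n^{-2d}+\sum_\tau K_\tau^{151}(\tau/n)^{3d}\Big)\le C(T/n)^{1/3}e_2(T).
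\]
The sum over $\tau$ is geometric because $d>0$, that is, because $H>1/2$. By Markov's inequality, $\Sigma\le e_2(T)/(2K)$ for all reference pairs, except with probability $K^{-6}$. This verifies \eqref{eq:hyp}.
\end{proof}

The two propositions together show that, for any deterministic $W$, w.o.p.
\begin{equation}\label{eq:key}
|A_W(\pi)|\le\|W\|_{H,n}\,K_{|\pi|}\,e_2(|\pi|)\quad\text{for all quasi-geodesics $\pi$ starting in $\cR_T$ with }|\pi|\le T .
\end{equation}

\section{Proofs of Theorems \ref{thm:stab} and \ref{thm:lim}}\label{sec:proof}
It remains to show that the maximisers of the inhomogeneous model are built from quasi-geodesics. In this section $\delta_0$ and the constants may depend on $M$.

\begin{lemma}\label{lem:cut}
Let $\|V\|_{H,n}\le M$ and $T\ge3T_0$. Assume the event of Lemma \ref{lem:fl}, and assume \eqref{eq:key} for both $V$ and $W$. Let $\pi$ be a $V$-maximiser contained in $\cR_T$.
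\begin{enumerate}
\item If $\pi$ is regular and $|\pi|\le T$, then $\pi$ is a quasi-geodesic.
\item Suppose $|\pi|=S\ge T$ and $|\Delta\pi|\le ST^{-1/3}$. Put $Q_*=SK_T^2T^{-2/3}$. Then
\begin{gather*}
|w(\pi)|+|A_V(\pi)|\le CQ_*,\qquad|A_W(\pi)|\le C\|W\|_{H,n}Q_*,\\
|\pi(t+s)-\pi(t)|\le C\big(r(\min(s,T))+\sqrt{sQ_*}+Q_*+T_0\big)\quad\text{for all }t\text{ and }s>0.
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Cutting the path.} Let $\tau\in[3T_0,T]$, and suppose that (1) is known for durations up to $\tau$. Let $\pi\subset\cR_T$ be any $V$-maximiser of duration $S\ge\tau$. Cut it into pieces with durations in $[\tau/2,\tau]$. Then repeatedly bisect each piece that is not regular and has duration at least $2T_0$. Each final piece is either regular, and hence a quasi-geodesic, or irregular with duration in $[T_0,2T_0)$. Let $Q$ be the sum of $q(\Delta\pi',|\pi'|)$ over the final pieces $\pi'$.

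The pieces bisected in one generation are disjoint and have durations comparable to some $s$. Each has $q\ge cK_s^2s^{1/3}$. By subadditivity of $q$, there are at most $CQ/(K_s^2s^{1/3})$ of them. Summing a geometric series over the generations gives
\[
\sum_{\pi'}\psi(|\pi'|)\le C\psi(\tau)\Lambda,\qquad\text{where }\Lambda=\frac S\tau+\frac Q{K_\tau^2\tau^{1/3}},
\]
both for $\psi(s)=K_ss^{1/3}$ and for $\psi(s)=K_se_2(s)$.

An irregular final piece has at most $C(T_0+q)\le CT_0q$ sites. Since $\om\le\log^2n$, it satisfies $|A_W|\le\|W\|_{H,n}e_1(1)q$. Moreover $e_1(1)\le e_2(\tau)/(K_\tau\tau^{1/3})$. Using \eqref{eq:key} on the regular pieces, we obtain
\begin{equation}\label{eq:c1}
|A_W(\pi)|\le C\|W\|_{H,n}K_\tau e_2(\tau)\Lambda ,
\end{equation}
and the same bound for $V$. Now apply \eqref{eq:fb} to each piece. As $K_\tau$ is large,
\begin{equation}\label{eq:c2}
w(\pi)+A_V(\pi)\le CK_\tau\tau^{1/3}\Lambda-cQ\le CSK_\tau\tau^{-2/3}-cQ/2 .
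\end{equation}

\emph{Proof of (1).} We use induction on $S=|\pi|$. Let $\gamma$ be the geodesic with the same endpoints. It is tame, and $\df(\pi)\le A_V(\pi)-A_V(\gamma)$.

If $S\le6T_0$, counting sites gives $\df(\pi)\le e_3(1)$, and $\pi$ is tame by Lemma \ref{lem:st}(2).

Otherwise, cut $\pi$ with $\tau=S/2$. By \eqref{eq:fa} and \eqref{eq:key},
\[
w(\pi)+A_V(\pi)\ge w(\gamma)+A_V(\gamma)\ge-CK_S^2S^{1/3}.
\]
So \eqref{eq:c2} gives $\Lambda\le C$, and then \eqref{eq:c1} gives $\df(\pi)\le CK_Se_2(S)\le e_3(S/3)$. By Lemma \ref{lem:st}(2), subpaths of duration at least $S/3$ satisfy both quasi-geodesic bounds, and those of duration $S/3$ are regular. The latter are quasi-geodesics by induction, and they contain all shorter subpaths.

\emph{Proof of (2).} Choose points on the chord of $\pi$ at time spacings in $[T/2,T]$, and join them by geodesics. These geodesics are regular, so comparison with their concatenation gives $w(\pi)+A_V(\pi)\ge-CQ_*$. Cut $\pi$ with $\tau=T$. Then \eqref{eq:c2} gives $Q\le CQ_*$, so $\Lambda\le CS/T$. The first two bounds follow from \eqref{eq:c1} and \eqref{eq:c2}.

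For the last bound, the whole pieces inside $[t,t+s]$ have total displacement at most $C(\sqrt{sQ}+Q)$, by subadditivity of $q$. Each of the at most two partial pieces is tame or has at most $C(T_0+Q)$ sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Take $D=1$ and $W=V-V'$. Fix a small $\delta$, and let $\delta^{(k)}=2^{-k}\delta$ for those $k\ge0$ with $\delta^{(k)}\ge n^{-1/2}$. With probability at least $1-C\delta$, the hypotheses of Lemma \ref{lem:cut} hold for $V$, $V'$ and $W$ at all the scales $T=\delta^{(k)}n$.

Let $\pi$ be a $V$- or $V'$-maximiser with rescaled endpoints in $\mathcal K$. Every path with these endpoints stays in $|x|\le Cn$, so $\pi\subset\cR_{\delta^{(k)}n}$ for the largest $k$.

Suppose $\pi\subset\cR_{\delta^{(k)}n}$ for some $k\ge1$. Lemma \ref{lem:cut}(2) applies with $Q_*\le Cn^{1/3}/\delta^{(k)}$, and gives $\max|\pi|\le Cn^{2/3}/\sqrt{\delta^{(k)}}$. For small $\delta$, this implies $\pi\subset\cR_{\delta^{(k-1)}n}$.

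By downward induction, $\pi\subset\cR_{\delta n}$. The lemma then gives $|A_W(\pi)|\le C\delta^{-1}n^{1/3}\|W\|_{H,n}$. Finally, $|G^V-G^{V'}|$ is at most the larger value of $|A_W|$ on the two maximisers. Choose $\delta$ with $C\delta\le\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Take $T=n^{1-\zeta/2}$. Choose the exponent in $\cR_T$ so large that this set contains every path from $(0,0)$ to $(0,S)$. Apply Lemma \ref{lem:cut}(2), with $Q_*\le Sn^{-2/3+\zeta/2}$ and $r(T)\le n^{2/3}$.
\end{proof}

For the scaling limit, use Skorokhod's theorem to couple the environments for different $n$ so that $\cL_n^0\to\cL$ locally uniformly, almost surely.

\begin{lemma}[Continuous potentials]\label{lem:cont}
Suppose the $U_n$ are uniformly bounded and converge locally uniformly to a continuous $U$. Then $\cL^U$ is continuous, and $\cL_n^{V_n}\to\cL^U$ locally uniformly in probability.
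\end{lemma}
\begin{proof}
The norms $\|V_n\|_{H,n}$ are bounded. Fix a compact $\mathcal K$ and a small $\delta$. The event used in the proof of Theorem \ref{thm:stab} has probability at least $1-C\delta$. It suffices to argue along any subsequence on which this event holds, and to show that $\cL_n^{V_n}(z_n)\to\cL^U(z)$ whenever $z_n\to z$ in $\mathcal K$. This yields both continuity and uniform convergence.

A piece of path with duration $hn+o(n)$, displacement $O(n^{2/3})$ and $|w|=O(n^{1/3})$ has $\sum\om=4hn+o(n)$. Hence, up to $o(1)$,
\begin{equation}\label{eq:riem}
h\inf U\le2^{-4/3}n^{-1/3}A_{V_n}\le h\sup U ,
\end{equation}
where the infimum and supremum are taken along the rescaled piece.

\emph{Upper bound.} By Lemma \ref{lem:cut}(2), the rescaled maximisers converge uniformly along a further subsequence, to a continuous path $\pi$. Fix a partition of time. On each piece $w\le G=O(n^{1/3})$, and the total of $w$ is at least $-Cn^{1/3}$. So \eqref{eq:riem} applies to each piece. Let $n\to\infty$, and then take the infimum over fine partitions. This bounds the upper limit by $|\pi|_\cL+\int U(\pi(t),t)\,dt\le\cL^U(z)$.

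\emph{Lower bound.} Take any continuous $\pi$ with endpoints $z$, and a fine partition. Join the corresponding lattice points by geodesics, using $z_n$ at the two ends. The rescaled value of $w$ converges to a limit that is at least $|\pi|_\cL$. By the ordering of geodesics, each piece lies between the two geodesics of zero displacement located at the positions of its endpoints. These two are tame. So the concatenation is uniformly close to $\pi$ when the partition is fine. By \eqref{eq:riem}, its rescaled value of $A_{V_n}$ is then close to $\int U(\pi(t),t)\,dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lim}]
Let $\ell=\fl{\e\nu_n}$ and $V_n^\e(x,t)=\ell^{-1}\sum_{y=0}^{\ell-1}V_n(x+y,t)$. For fixed $\e$, the rescaled potentials of $V_n^\e$ are bounded and converge locally uniformly to $U^\e$. By Lemma \ref{lem:cont}, $\cL_n^{V_n^\e}\to\cL^{U^\e}$.

The sum of $V_n-V_n^\e$ over a row interval $J$ is at most $C(\min(|J|,\ell)/n^{2/3})^H$ in absolute value. For $H'\in(1/2,H)$, this gives $\|V_n-V_n^\e\|_{H',n}\le C\e^{H-H'}$. Apply Theorem \ref{thm:stab} with exponent $H'$. For every compact $\mathcal K$ and every $\zeta>0$,
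\[
\lim_{\e\to0}\limsup_{n\to\infty}\P\Big\{\sup_{\mathcal K}|\cL_n^{V_n}-\cL_n^{V_n^\e}|>\zeta\Big\}=0 .
\]
Hence $(\cL^{U^\e})$ is Cauchy in probability, which proves (1). The same estimate shows that, in our coupling, $\cL_n^{V_n}$ converges in probability to the limit. This proves (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} C.~Bahadoran and T.~Bodineau, Quantitative estimates for the flux of TASEP with dilute site disorder, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{BBP} J.~Baik, G.~Ben Arous and S.~P\'ech\'e, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, \emph{Ann. Probab.} 33 (2005).
\bibitem{BBS1} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen, Non-existence of bi-infinite geodesics in the exponential corner growth model, \emph{Forum Math. Sigma} 8 (2020).
\bibitem{BBS2} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen, Local stationarity of exponential last passage percolation, arXiv:2001.03961.
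\bibitem{Ba} Yu.~Baryshnikov, GUEs and queues, \emph{Probab. Theory Related Fields} 119 (2001).
\bibitem{BGZ} R.~Basu, S.~Ganguly and L.~Zhang, Temporal correlation in last passage percolation with flat initial condition via Brownian comparison, \emph{Comm. Math. Phys.} 383 (2021).
\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.
\bibitem{Bh1} M.~Bhatia, Moderate deviation and exit time estimates for stationary last passage percolation, \emph{J. Stat. Phys.} 181 (2020).
\bibitem{Bh2} M.~Bhatia, A non-trivial dynamics on the directed landscape, arXiv:2609.35124.
\bibitem{BPe} A.~Borodin and S.~P\'ech\'e, Airy kernel with two sets of parameters in directed percolation and random matrix theory, \emph{J. Stat. Phys.} 132 (2008).
\bibitem{BPt} A.~Borodin and L.~Petrov, Inhomogeneous exponential jump model, \emph{Probab. Theory Related Fields} 172 (2018).
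\bibitem{BGS} J.~Butt, N.~Georgiou and E.~Scalas, Hydrodynamic limits for TASEP with space-time discontinuities, arXiv:2605.13512.
\bibitem{Cal} J.~Calder, Directed last passage percolation with discontinuous weights, \emph{J. Stat. Phys.} 158 (2015).
\bibitem{CaG} R.~Catellier and M.~Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{Ch} S.~Chatterjee, A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} 47 (2019).
\bibitem{CG} F.~Ciech and N.~Georgiou, Last passage percolation in an exponential environment with discontinuous rates, arXiv:1808.00917.
\bibitem{CH} I.~Corwin and A.~Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
\bibitem{CT} I.~Corwin and L.-C.~Tsai, SPDE limit of weakly inhomogeneous ASEP, \emph{Electron. J. Probab.} 25 (2020).
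\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{DV} D.~Dauvergne and B.~Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{EK} N.~El Karoui, Tracy--Widom limit for the largest eigenvalue of a large class of complex sample covariance matrices, \emph{Ann. Probab.} 35 (2007).
\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen, Right-tail moderate deviations in the exponential last-passage percolation, arXiv:2004.04285.
\bibitem{FS} W.-T.~Fan and T.~Sepp\"al\"ainen, Joint distribution of Busemann functions in the exactly solvable corner growth model, \emph{Probab. Math. Phys.} 1 (2020).
\bibitem{GH} S.~Ganguly and A.~Hammond, Stability and chaos in dynamical last passage percolation, \emph{Commun. Amer. Math. Soc.} 4 (2024).
\bibitem{GZ} S.~Ganguly and L.~Zhang, Fractal geometry of the space-time difference profile in the directed landscape via construction of geodesic local times, arXiv:2204.01674.
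\bibitem{GKS} N.~Georgiou, R.~Kumar and T.~Sepp\"al\"ainen, TASEP with discontinuous jump rates, \emph{ALEA} 7 (2010).
\bibitem{J} K.~Johansson, Shape fluctuations and random matrices, \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{Kr} J.~Krug, Phase separation in disordered exclusion models, \emph{Braz. J. Phys.} 30 (2000).
\bibitem{RT} L.~Rolla and A.~Teixeira, Last passage percolation in macroscopically inhomogeneous media, \emph{Electron. Commun. Probab.} 13 (2008).
\bibitem{TB} G.~Tripathy and M.~Barma, Steady state and dynamics of driven diffusive systems with quenched disorder, \emph{Phys. Rev. Lett.} 78 (1997).
\end{thebibliography}
\end{document}
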